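\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}

\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\st}{\mathrm{St}^{\mathrm p}}
\newcommand{\sto}{\mathrm{St}^{0}}
\newcommand{\fix}{\mathrm{Fix}}
\newcommand{\rist}{\mathrm{rist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\p}{\mathrm{p}}
\newcommand{\ch}{\mathrm{Char}}
\newcommand{\ich}{\mathrm{IChar}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Classification of characters on branch groups and embeddings into the hyperfinite factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the characters on any countable weakly branch group correspond bijectively to invariant random pairs consisting of a closed subset of the boundary and a locally trivial indecomposable character of its pointwise stabilizer. In particular, every such group has a continuum of faithful indecomposable characters, which Dudko and Grigorchuk proved for branch groups. For finite-state regular branch groups we list all indecomposable characters and deduce that the Grigorchuk group is Hilbert--Schmidt stable. Finally, a weakly branch group has an embedding generating the hyperfinite II$_1$ factor if and only if its boundary orbit equivalence relation is hyperfinite, and then it has a continuum of them. This condition can fail: we construct a branch group with property (T).
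\end{abstract}

\section{Introduction.}
This article has two aims. The first is to describe all characters on groups of branch type. The second is to determine which of these groups can generate the Murray--von Neumann hyperfinite II$_1$ factor $\mathfrak R$.

A character on a countable group $G$ is a normalized positive definite class function. The characters form a Choquet simplex \cite{Thoma}. Its extreme points, the indecomposable characters, classify the finite factor representations of $G$ up to quasi-equivalence. Every invariant random subgroup (IRS) $H$ gives a character, whose value at $g$ is the probability that $g\in H$. However, an ergodic IRS may give a decomposable character, and most characters do not come from IRS's at all.

Let $G$ be a weakly branch group acting on a rooted tree $T$. Bencs and T\'oth \cite{BT} obtained a continuum of ergodic IRS's of $G$ from random translates of closed subsets of $\partial T$. Dudko and Grigorchuk, who had found countably many indecomposable characters in \cite{DG18}, studied the characters of these IRS's in \cite{DG23}. Their main theorem provides a continuum of distinct characters on $G$, which are indecomposable if $G$ is branch. They deduce that an \emph{amenable branch} group has $2^{\aleph_0}$ inequivalent embeddings into the unitary group $U(\mathfrak R)$, each with image generating $\mathfrak R$.

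We replace this existence theorem by a description of all characters on all countable weakly branch groups (Theorem \ref{ThMain}). One consequence is that \emph{every} closed subset of $\partial T$ gives an indecomposable character, with no need for $G$ to be branch. For branch groups we turn the description into a list, indexed by the rays of an explicit countable forest, and we find the exact condition under which this list is correct (Theorem \ref{ThBranch}). The condition holds for the Grigorchuk group, the Gupta--Sidki groups and the Hanoi Towers group. It follows that these groups are Hilbert--Schmidt stable.

For embeddings we obtain a dichotomy (Theorem \ref{ThEmbeddings}). A weakly branch group has either a continuum of inequivalent embeddings generating $\mathfrak R$ or none, according to whether its orbit equivalence relation on $\partial T$ is hyperfinite or not. The first case includes the Basilica group, as well as some non-amenable groups. The second case occurs even for branch groups, since we construct one with Kazhdan's property (T). We know of no earlier example of such a group.

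The closest earlier structural result is due to Zheng \cite{Zheng}. She showed that an IRS of a weakly branch group contains commutator subgroups of rigid stabilizers away from its fixed point set, and deduced permutation stability of the Grigorchuk group. Theorem \ref{ThMain} and Corollary \ref{CoStable} are counterparts of these results for characters. A character has no fixed point set a priori, and the main step is to find one inside its von Neumann algebra. For this we use projections onto the vectors fixed by subgroups with small support. That tool comes from \cite{DM13,DG18}; Dudko and Medynets recently used it to classify the characters of full groups of Cantor minimal systems \cite{DM26}. Our Kazhdan group is built by the method of Caprace--Kassabov \cite{CK} and Bartholdi--Kassabov \cite{BK}.

Section \ref{SecPrelim} fixes notation, and Subsection \ref{SubsecMain} states the results. Sections \ref{SecMain} and \ref{SecBranch} treat characters on weakly branch and on branch groups. Section \ref{SecEmbeddings} deals with embeddings, and Section \ref{SecKazhdan} with property (T).

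\section{Preliminaries.}\label{SecPrelim}
\subsection{Branch and weakly branch groups.}
See \cite{BGS} for background. Let $T$ be a locally finite spherically homogeneous rooted tree in which every vertex has at least two children, for instance the $d$-regular tree $T_d$. We write $V_n$ for the $n$th level, $T_v$ for the subtree below $v$, and $\mu$ for the uniform probability measure on the boundary $\partial T$. The sets $\partial T_v$ are called cylinders.

Let $G<\aut(T)$. For $U\subset\partial T$ denote by $G_U$ the group of elements of $G$ acting trivially outside $U$. Put
$$R_v=G_{\partial T_v},\qquad D_v=[R_v,R_v],\qquad \rist_G(n)=\prod_{v\in V_n}R_v .$$
\begin{Def}
A group $G<\aut(T)$ transitive on all levels is \emph{weakly branch} if all $R_v$ are nontrivial, and \emph{branch} if all $\rist_G(n)$ have finite index.
\end{Def}
For $g\in\aut(T_d)$ the section $g|_v$ is defined by $g(vx)=g(v)g|_v(x)$, and $g$ is \emph{finite-state} if it has finitely many sections. A level-transitive group $G<\aut(T_d)$ is \emph{regular branch} if it is closed under taking sections and has a finite index subgroup $K$ which contains the product $K^d$ of the copies of $K$ acting below the vertices of $V_1$. Such a group is branch.

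From now on $G$ is a countable weakly branch group. The second part of the next lemma is a form of Ab\'ert's argument for non-linearity \cite{Abert}.
\begin{Lm}\label{LmOrbits}
Let $v$ be a vertex.
\begin{itemize}
\item[$1)$] All orbits of $D_v$ on $\partial T_v$ are infinite.
\item[$2)$] For every $k$ there is $n$ such that every $k$-dimensional representation of $R_v$ is trivial on $D_w$ for all $w\in V_n\cap T_v$.
\end{itemize}
\end{Lm}
\begin{proof}
If $g\in R_v$ moves a vertex $u$, it commutes with no nontrivial element of $R_u$. So all the groups $D_v$ are nontrivial. The stabilizer of $v$ normalizes $D_v$ and is transitive on $V_n\cap T_v$. Hence the $D_v$-orbits in $V_n\cap T_v$ have a common size $s_n$, which is non-decreasing in $n$. Suppose that $s_n=s_m$ for all $n\geqslant m$. Then an element of $D_v$ fixing $w\in V_m\cap T_v$ fixes all descendants of $w$. This is false for the nontrivial elements of $D_w<D_v$. Thus $s_n\to\infty$, which gives $1)$.

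Take $n$ with $s_n>k^2$, and let $\rho$ be a $k$-dimensional representation. If $\rho(R_w)$ is non-abelian for some $w\in V_n\cap T_v$, the same holds for each $u$ in the $D_v$-orbit of $w$. Choose non-commuting $a_u,b_u\in\rho(R_u)$. As $b_u$ commutes with $a_{u'}$ for $u'\neq u$, the $s_n$ matrices $a_u$ are linearly independent. This contradicts $s_n>k^2$.
\end{proof}

\subsection{Closed sets and their stabilizers.}
Let $\mathcal U_n$ be the set of all unions of cylinders of level $n$, including $\varnothing$. For $U\in\mathcal U_{n+1}$ let $U^-$ be the largest element of $\mathcal U_n$ contained in $U$. Let $\mathcal C$ be the space of closed subsets of $\partial T$, and for $C\in\mathcal C$ let $U_n(C)$ be the largest element of $\mathcal U_n$ disjoint from $C$. The map $C\mapsto(U_n(C))_n$ identifies $\mathcal C$ with the compact space $\varprojlim\mathcal U_n$.

Denote by $\st(C)$ the pointwise stabilizer of $C$ in $G$. The groups $G_{U_n(C)}$ form an increasing sequence of normal subgroups of $\st(C)$. Their union $\sto(C)$ consists of the elements acting trivially near $C$. Notice also that
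\begin{equation}\label{EqInner}
\rist_G(n)\text{ preserves each }U\in\mathcal U_n\text{ and acts on }G_U\text{ by inner automorphisms.}
\end{equation}
Indeed, each $R_v$ with $v\in V_n$ either lies in $G_U$ or commutes with it.

Let $\overline G$ be the closure of $G$ in $\aut(T)$ and $\lambda$ its Haar probability measure. Write $[C]$ for the $\overline G$-orbit of $C$ and $\lambda_{[C]}$ for the image of $\lambda$ under $h\mapsto hC$. Since $G$ is dense in the compact group $\overline G$, the $\lambda_{[C]}$ are exactly the ergodic $G$-invariant probability measures on $\mathcal C$ (see \cite{BT}).
\begin{Def}
The group $G$ has \emph{negligible germs} if for every $C\in\mathcal C$ one has $\st(B)=\sto(B)$ for $\lambda_{[C]}$-almost all $B$.
\end{Def}

\subsection{Characters.}
We write $\ch(H)$ and $\ich(H)$ for the sets of characters and of indecomposable characters on a countable group $H$, with the topology of pointwise convergence. For a positive definite function $\varphi$ let $(\pi_\varphi,\mathcal H_\varphi,\xi_\varphi)$ be its GNS triple and $\mathcal M_\varphi=\pi_\varphi(H)''$. We use the following standard facts \cite{Thoma,BH}. If $\varphi$ is a character, then $\xi_\varphi$ defines a faithful normal trace on $\mathcal M_\varphi$, and $\varphi$ is indecomposable if and only if $\mathcal M_\varphi$ is a factor. Every character is the barycenter of a unique probability measure on $\ich(H)$. In particular, indecomposable characters are linearly independent, and the convex hull of finitely many of them is a closed face of $\ch(H)$.

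A character $\varphi$ is \emph{faithful} if $\varphi(g)\neq1$ for $g\neq e$, that is, if $\pi_\varphi$ is injective. Functions on subgroups of $G$ are always \emph{extended by zero} to $G$. This preserves positive definiteness.

Two of the characters on $G$ attached to a closed set $C$ in \cite{DG23} are
$$\psi^\p_C(g)=\lambda_{[C]}(\{B:g\in\st(B)\}),\qquad \chi_C^\p(g)=\lambda_{[C]}(\{B:gB=B\}).$$

\subsection{The main results.}\label{SubsecMain}
Call a function $\varphi$ on $G$ \emph{locally trivial off $C$} if every point of $\partial T\setminus C$ lies in a cylinder $\partial T_w$ such that $\varphi\equiv1$ on $D_w$. Set
$$\mathcal Z=\{(C,\varphi):C\in\mathcal C,\ \varphi\in\ich(\st(C)),\ \varphi\text{ is locally trivial off }C\}.$$
We will see that $\mathcal Z$ is a Borel subset of $\mathcal C\times\mathbb C^G$. The group $G$ acts on it by $h(C,\varphi)=(hC,\varphi(h^{-1}\cdot h))$.
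\begin{Th}\label{ThMain}
Let $G$ be a countable weakly branch group. The formula
\begin{equation}\label{EqMain}
\chi(g)=\int\varphi(g)\dd\eta(C,\varphi)
\end{equation}
defines an affine bijection from the set of $G$-invariant probability measures $\eta$ on $\mathcal Z$ onto $\ch(G)$. The character $\chi$ is indecomposable if and only if $\eta$ is ergodic.
\end{Th}
Denote by $\eta_\chi$ the measure corresponding to $\chi$. If $\chi$ is indecomposable, the projection of $\eta_\chi$ to $\mathcal C$ equals $\lambda_{[C]}$ for a unique class $[C]$. We call it the \emph{singular class} of $\chi$.
\begin{Co}\label{CoMain}
Let $G$ be a countable weakly branch group.
\begin{itemize}
\item[$1.$] For every closed $C\subset\partial T$ the character $\psi_C^\p$ is indecomposable and has singular class $[C]$.
\item[$2.$] Let $\chi\in\ich(G)$ have singular class $[C]$. If $C\neq\varnothing$, then $\chi$ is faithful and $\mathcal M_\chi$ is a II$_1$ factor. If $C=\varnothing$, then $\chi$ factors through $G/[\rist_G(n),\rist_G(n)]$ for some $n$.
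\end{itemize}
In particular, $G$ has $2^{\aleph_0}$ faithful indecomposable characters of type II$_1$.
\end{Co}
The continuum $\mathfrak C_2$ in the main theorem of \cite{DG23} consists of classes for which $\chi_C^\p=\psi_C^\p$. So Corollary \ref{CoMain} removes from that theorem the assumption that $G$ is branch.

Now let $G$ be branch. Consider the pairs $(U,\rho)$, where $U\in\mathcal U_n$ and $\rho$ is the normalized trace of a finite-dimensional irreducible unitary representation of $G_U$. Let $\Omega_n$ be the set of $G$-orbits of such pairs. By \eqref{EqInner} each orbit $q\in\Omega_n$ is finite, so it defines a character on $G$:
$$\chi_q=\frac1{|q|}\sum_{(U,\rho)\in q}\rho .$$
If $(U,\rho)\in q\in\Omega_{n+1}$, then $G_U$ preserves $U^-$ and normalizes $G_{U^-}$. By Clifford's theorem the pairs $(U^-,\rho')$, with $\rho'$ an irreducible constituent of $\rho|_{G_{U^-}}$, lie in a single orbit $q^-\in\Omega_n$. Thus the sets $\Omega_n$ are the levels of a forest, which is countable for instance when all the groups $R_v/D_v$ are finite. Let $\Omega$ be the set of its rays, that is, of sequences $\omega=(\omega_n)_{n\geqslant0}$ with $\omega_n\in\Omega_n$ and $\omega_{n+1}^-=\omega_n$.
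\begin{Th}\label{ThBranch}
Let $G$ be a countable branch group. For every $\omega\in\Omega$ the pointwise limit $\chi_\omega=\lim_n\chi_{\omega_n}$ exists, and different rays give different characters. One has
$$\ich(G)=\{\chi_\omega:\omega\in\Omega\}$$
if and only if $G$ has negligible germs.
\end{Th}
Groups of finitary automorphisms have negligible germs, because their elements have open fixed point sets. The main examples are provided by the next statement.
\begin{Prop}\label{PropGerms}
Every regular branch group of finite-state automorphisms of $T_d$ has negligible germs.
\end{Prop}
Thus Theorem \ref{ThBranch} lists the indecomposable characters of the Grigorchuk group $\mathcal G$, its overgroup $\widetilde{\mathcal G}$, the Gupta--Sidki groups, the Hanoi Towers group $H^{(3)}$ and $\mathrm{IMG}(z^2+i)$.
\begin{Ex}
Let $G$ be the group of all finitary automorphisms of $T_2$. For $x\in\partial T_2$ let $u_i(x)$ be the sibling of the $i$th vertex of $x$. Then $G_{U_n(\{x\})}=\prod_{i\leqslant n}R_{u_i(x)}\cong G^n$. The indecomposable characters with singular class $[\{x\}]$ are
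$$\chi(g)=\int_{\fix(g)}\prod_{i\geqslant1}\rho_i(g|_{u_i(y)})\dd\mu(y),$$
where $(\rho_i)$ is any sequence of normalized finite-dimensional irreducible characters of $G$.
\end{Ex}
\begin{Rem}\label{RemWreath}
Every countable subgroup of $\aut(T_d)$ lies in a smallest subgroup $G$ satisfying $G=G\wr S_d$, and this $G$ is countable and branch. Starting from an element whose fixed point set is nowhere dense and has positive measure, we get a branch group whose germs are not negligible (take $C$ to be a point). For such groups, and for groups that are only weakly branch, we have the parametrization of Theorem \ref{ThMain} but do not claim a list of the ergodic measures on $\mathcal Z$.
\end{Rem}
A group is \emph{Hilbert--Schmidt stable} if its asymptotic homomorphisms to the groups $U(n)$, with the normalized Hilbert--Schmidt metric, are asymptotically close to homomorphisms. Hadwin and Shulman \cite{HS} proved that a countable amenable group has this property if and only if all its characters are pointwise limits of normalized traces of finite-dimensional unitary representations.
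\begin{Co}\label{CoStable}
On a countable branch group with negligible germs every character is a pointwise limit of normalized traces of finite-dimensional unitary representations. If the group is amenable, it is Hilbert--Schmidt stable. In particular, the Grigorchuk group is Hilbert--Schmidt stable.
\end{Co}
Call an embedding $\theta:G\to U(\mathfrak R)$ \emph{generating} if $\theta(G)''=\mathfrak R$. The embeddings constructed in \cite{DG23} are of this kind.
\begin{Th}\label{ThEmbeddings}
For a countable weakly branch group $G$ the following are equivalent:
\begin{itemize}
\item[$1)$] $G$ has a generating embedding into $U(\mathfrak R)$;
\item[$2)$] $G$ has $2^{\aleph_0}$ generating embeddings lying in pairwise different $\aut(\mathfrak R)$-orbits;
\item[$3)$] the orbit equivalence relation of $G$ on $(\partial T,\mu)$ is hyperfinite.
\end{itemize}
\end{Th}
Condition $3)$ holds for amenable groups \cite{CFW}, but not only for them. The automorphisms of $T_2$ changing finitely many letters of each ray form a group $L=L\wr S_2$. Placing finite $2$-groups below the vertices $1^n0$, we see that $L$ contains their unrestricted product, and hence a non-abelian free group. Remark \ref{RemWreath} now gives a non-amenable branch subgroup of $L$. Its orbit relation is the tail relation, which is hyperfinite. On the other hand, condition $3)$ is not automatic.
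\begin{Th}\label{ThKazhdan}
There is a regular branch group $\Gamma$ of finite-state automorphisms of $T_d$, $d=67^5$, with property (T). It has no generating embedding into $U(\mathfrak R)$.
\end{Th}

\section{On characters of weakly branch groups: the proof of Theorem \ref{ThMain}.}\label{SecMain}
\subsection{The random closed set of a representation.}\label{SubsecProj}
Let $\pi$ be any unitary representation of $G$. Let $P_v\in\pi(D_v)''$ be the projection onto the $D_v$-fixed vectors. If $w\in T_v$, then $P_v\leqslant P_w$. If $T_v$ and $T_w$ are disjoint, then $D_v$ and $D_w$ commute. So all the $P_v$ commute, and the limit
$$Q_v=\lim_{n\to\infty}\prod_{w\in V_n\cap T_v}P_w$$
is increasing. The projections $Q_v$ commute, $\pi(g)Q_v\pi(g)^*=Q_{gv}$, and $Q_v$ is the product of the $Q_w$ over the children $w$ of $v$. Moreover, $Q_v$ belongs to the center of $\pi(R_v)''$. For $U\in\mathcal U_n$ put
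$$E_{n,U}=\prod_{v\in V_n,\ \partial T_v\subset U}Q_v\prod_{v\in V_n,\ \partial T_v\not\subset U}(1-Q_v).$$
For fixed $n$ these projections sum to $1$, and $E_{n,U}=\sum_{W^-=U}E_{n+1,W}$. Hence there is a projection-valued measure $E$ on $\mathcal C$ with $E(\{C:U_n(C)=U\})=E_{n,U}$. One may think of $Q_v$ as the event that a random closed set misses $\partial T_v$.

Choose a symmetric probability measure $a_v$ with support $D_v$ and $a_v(e)\geqslant1/2$. Then $\pi(a_v)^k\to P_v$ strongly. So every polynomial $Q$ in the $Q_v$ is obtained from operators $\pi(a)$, $a\in\ell^1(G)$, by two bounded sequential strong limits, with the elements $a$ independent of $\pi$. It follows that intertwiners of representations intertwine the operators $Q$. It also follows that
$$\varphi(gQ):=(\pi_\varphi(g)Q\xi_\varphi,\xi_\varphi)$$
is a Borel function of the normalized positive definite function $\varphi$, and that it commutes with integration over $\varphi$.

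Call a pair $(C,\varphi)$ \emph{admissible} if $\varphi$ is a normalized positive definite function on $G$ vanishing outside $\st(C)$, and $\varphi(Q_v)=1$ whenever $\partial T_v\cap C=\varnothing$. By compactness of $\partial T_v$, the last condition holds if $\varphi$ is locally trivial off $C$.
\begin{Lm}\label{LmAdmissible}
Let $(C,\varphi)$ be admissible.
\begin{itemize}
\item[$1)$] $E_{n,U}\xi_\varphi=\xi_\varphi$ if $U=U_n(C)$, and $E_{n,U}\xi_\varphi=0$ otherwise.
\item[$2)$] If $\varphi\in\ich(\st(C))$, then $(C,\varphi)\in\mathcal Z$.
\end{itemize}
\end{Lm}
\begin{proof}
Let $x\in C\cap\partial T_w$. By Lemma \ref{LmOrbits} there are $h_1,h_2,\ldots\in D_w$ with the points $h_ix$ distinct. Then $h_j^{-1}h_i\notin\st(C)$ for $i\neq j$, so the vectors $\pi_\varphi(h_i)\xi_\varphi$ are orthonormal. They tend weakly to $0$ and have the same image under $P_w$, whence $P_w\xi_\varphi=0$. Consequently $Q_v\xi_\varphi=0$ whenever $\partial T_v$ meets $C$. For all other $v$ we have $Q_v\xi_\varphi=\xi_\varphi$. This proves $1)$.

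For $2)$ fix $n$ and work in the GNS representation of the group $\st(C)$, which generates a factor. For $m\geqslant n$ consider the product of the $P_w$ over all $w\in V_m$ with $\partial T_w\subset U_n(C)$. It is central, hence equal to $0$ or $1$. These products increase to a projection fixing $\xi_\varphi$, so one of them is $1$. As $n$ is arbitrary, $\varphi$ is locally trivial off $C$.
\end{proof}
Part $1)$ has the following consequence. If \eqref{EqMain} holds for some probability measure $\eta$ on admissible pairs, then
\begin{equation}\label{EqRecover}
\chi(gE_{n,U})=\int_{\{U_n(C)=U\}}\varphi(g)\dd\eta(C,\varphi)\qquad(g\in G,\ U\in\mathcal U_n).
\end{equation}

\subsection{A vanishing lemma.}
Fix $\chi\in\ch(G)$. Put $\pi=\pi_\chi$, and let $\tau$ be the trace on $\mathcal M_\chi$.
\begin{Lm}\label{LmTypeII}
For every vertex $v$ the algebra $\pi(R_v)''(1-Q_v)$ is zero or of type II$_1$.
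\end{Lm}
\begin{proof}
The algebra $\mathcal N=\pi(R_v)''$ is finite. Let $z$ be a central projection with $\mathcal Nz$ of type I$_k$. Then $\mathcal Nz\cong M_k(C(Y))$ for a compact space $Y$, so its $k$-dimensional representations separate its elements. By Lemma \ref{LmOrbits} there is $n$ such that $\pi(h)z=z$ for all $h\in D_w$ and $w\in V_n\cap T_v$. Hence $z\leqslant Q_v$.
\end{proof}
The next proof adapts the classical reason why the flip on the tensor square of a II$_1$ factor is outer (cf.\ \cite{Sakai}).
\begin{Lm}\label{LmVanish}
Let $U\in\mathcal U_n$ and $w\in V_n$ with $\partial T_w\not\subset U$. If $gw\neq w$, then $\tau(\pi(g)E_{n,U})=0$.
\end{Lm}
\begin{proof}
Put $u=\pi(g)$, $\mathcal N=\pi(R_w)''$ and $f=1-Q_w$. Then $E_{n,U}\leqslant f$. The projection $E_{n,U}$ commutes with $\mathcal N$, since $R_w$ fixes $V_n$. The algebra $u\mathcal Nu^*=\pi(R_{gw})''$ also commutes with $\mathcal N$.

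By Lemma \ref{LmTypeII}, for every $k$ there are matrix units $(e_{ij})_{i,j\leqslant k}$ in $\mathcal N$ with $\sum e_{ii}=f$. Set $S=\sum_{i,j}e_{ij}\,ue_{ji}u^*$. The two systems of matrix units commute, so $S^*S=f\,ufu^*$ and $\|S\|\leqslant1$. On the other hand,
$$\tau(SuE_{n,U})=\sum_{i,j}\tau(e_{ij}ue_{ji}E_{n,U})=\sum_{i,j}\tau(ue_{jj}E_{n,U})=k\,\tau(uE_{n,U}).$$
Thus $|\tau(uE_{n,U})|\leqslant1/k$ for all $k$.
\end{proof}

\subsection{Existence and uniqueness of $\eta$.}\label{SubsecField}
Let $\nu=\tau\circ E$, a $G$-invariant probability measure on $\mathcal C$. For each $g$ the functions
$$C\mapsto\tau(\pi(g)E_{n,U_n(C)})/\tau(E_{n,U_n(C)})$$
form a bounded martingale on $(\mathcal C,\nu)$. Denote its limit by $\varphi_C(g)$. Then
\begin{equation}\label{EqField}
\chi(gE_{n,U})=\int_{\{U_n(C)=U\}}\varphi_C(g)\dd\nu(C).
\end{equation}
On an invariant conull set the function $\varphi_C$ is normalized and positive definite, and $\varphi_{hC}(hgh^{-1})=\varphi_C(g)$ for all $g,h\in G$. Indeed, each term of the martingale has these properties.

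Suppose that $gv\neq v$. Then $g$ moves every descendant of $v$. By Lemma \ref{LmVanish}, $\varphi_C(g)=0$ for almost all $C$ meeting $\partial T_v$. Hence almost every $\varphi_C$ vanishes outside $\st(C)$, and by equivariance it is a character on $\st(C)$.

The left side of \eqref{EqField} is the matrix coefficient of the vector $E_{n,U}\xi_\chi$. This vector is fixed by $Q_v$ if $v\in V_n$ and $\partial T_v\subset U$. For such $v$ we get $\varphi_C(Q_v)=1$ almost everywhere on $\{U_n(C)=U\}$. So almost all pairs $(C,\varphi_C)$ are admissible.

Let $\eta_C$ be the probability measure on $\ich(\st(C))$ with barycenter $\varphi_C$. We check that it depends measurably on $C$. The set $\mathcal K=\{(C,\varphi):\varphi\in\ch(\st(C))\}$ is Borel, since $g\in\st(C)$ is a closed condition on $C$. The pairs with $\varphi$ decomposable form the projection of the Borel set
$$\{(C,\varphi,\varphi_1,\varphi_2):(C,\varphi_1),(C,\varphi_2)\in\mathcal K,\ \varphi_1\neq\varphi_2,\ 2\varphi=\varphi_1+\varphi_2\},$$
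whose sections over $(C,\varphi)$ are $\sigma$-compact. This projection is Borel by the Arsenin--Kunugui theorem \cite[18.18]{Kechris}. Therefore $\mathcal Z$ is Borel, and so is the set of pairs $(C,\zeta)$ with $\zeta$ a probability measure on $\ich(\st(C))$. The barycenter map is a Borel bijection of the latter set onto $\mathcal K$. Its inverse is Borel by \cite[15.2]{Kechris}, as required.

Put $\eta=\int\delta_C\times\eta_C\dd\nu(C)$. By \eqref{EqField} it satisfies \eqref{EqMain}. If $\varphi_C(Q_v)=1$, then $\varphi(Q_v)=1$ for $\eta_C$-almost all $\varphi$. So $\eta$ is concentrated on admissible pairs, and hence on $\mathcal Z$ by Lemma \ref{LmAdmissible}.

Let $\eta'$ be any probability measure on $\mathcal Z$ satisfying \eqref{EqMain}. Comparing \eqref{EqRecover} with \eqref{EqField}, we see that $\eta'$ projects to $\nu$ and that its conditional measure over almost every $C$ has barycenter $\varphi_C$. This conditional measure must be $\eta_C$, so $\eta'=\eta$. Applying this to the translates of $\eta$ shows that $\eta$ is $G$-invariant.

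Conversely, for an invariant $\eta$ the integral \eqref{EqMain} is a normalized positive definite class function. We have obtained an affine bijection. The extreme invariant measures are the ergodic ones, so Theorem \ref{ThMain} is proved.\qed

\subsection{The proof of Corollary \ref{CoMain}.}
The map $B\mapsto(B,\one_{\st(B)})$ from $[C]$ to $\mathcal Z$ is Borel and equivariant. The image of $\lambda_{[C]}$ is therefore ergodic, and its barycenter is $\psi_C^\p$. This proves part 1.

Let $\chi$ have singular class $[C]$, and let $o$ be the root, so that $R_o=G$ and $\tau(Q_o)=\lambda_{[C]}(\{\varnothing\})$. Suppose that $C$ contains a point $x$. Then $Q_o=0$, and $\mathcal M_\chi$ is of type II$_1$ by Lemma \ref{LmTypeII}. If $\chi(g)=1$, then by \eqref{EqMain} $g$ fixes $hx$ for $\lambda$-almost all $h$. So $\mu(\fix(g))=1$ and $g=e$. If $C=\varnothing$, then $(\varnothing,\chi)$ is admissible. By Lemma \ref{LmAdmissible} and compactness, $\chi\equiv1$ on all $D_w$ of some level.

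Finally, there is a continuum of classes $[C]$. Indeed, the set of levels at which two points of $C$ diverge depends only on $[C]$, and it can be any set of levels.\qed

\section{On characters of branch groups.}\label{SecBranch}
In this section $G$ is a countable branch group.
\subsection{The proof of Theorem \ref{ThBranch}.}
For $q\in\Omega_n$ and $U\in\mathcal U_n$ let $F(q,U)$ be the convex hull of $\{\rho:(U,\rho)\in q\}$. It is a closed, possibly empty, face of $\ch(G_U)$. Say that a pair $(C,\varphi)$ \emph{lies over} $\omega\in\Omega$ if
$$\varphi|_{G_{U_n(C)}}\in F(\omega_n,U_n(C))\quad\text{for all }n.$$
By linear independence, a pair lies over at most one ray. A measure lies over $\omega$ if almost all pairs do.
\begin{Lm}\label{LmErgodicRay}
Every ergodic invariant probability measure $\eta$ on $\mathcal Z$ lies over some ray $\omega$, and
\begin{equation}\label{EqLimit}
\lim_{n\to\infty}\chi_{\omega_n}(g)=\int\one_{\sto(C)}(g)\varphi(g)\dd\eta(C,\varphi).
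\end{equation}
\end{Lm}
\begin{proof}
Let $(C,\varphi)\in\mathcal Z$ and $U=U_n(C)$. For large $m$ the character $\varphi|_{G_U}$ is trivial on the commutator subgroup of $G_U\cap\rist_G(m)$, so it factors through a virtually abelian group. Let $\mathcal N$ be the algebra generated by $G_U$ in the GNS representation of $\st(C)$. The group $\st(C)$ acts on the center of $\mathcal N$ by conjugation. The action is ergodic because $\varphi$ is indecomposable, and it factors through a finite group by \eqref{EqInner}. Hence $\mathcal N$ is a finite sum of factors, which are permuted transitively. Each of them is a finite factor generated by a virtually abelian group, hence a matrix algebra. Thus $\varphi|_{G_U}\in F(\omega_n,U)$ for a unique $\omega_n\in\Omega_n$. Restricting from level $n+1$ to level $n$ gives $\omega_{n+1}^-=\omega_n$. So $(C,\varphi)$ lies over a ray $\omega$, which depends only on its $G$-orbit.

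The average over $G/\rist_G(n)$ of any probability measure on the orbit $\omega_n$ is uniform. Hence for $U\in\mathcal U_n$ and $g\in G_U$
\begin{equation}\label{EqAverage}
\frac1{[G:\rist_G(n)]}\sum_{\substack{h\in G/\rist_G(n)\\ hU_n(C)=U}}\varphi(h^{-1}gh)=\frac1{|\omega_n|}\sum_{\rho:(U,\rho)\in\omega_n}\rho(g).
\end{equation}
The left sides are countably many invariant Borel functions on $\mathcal Z$, so they are constant $\eta$-almost everywhere. The right sides determine $\omega$. Therefore $\eta$ lies over a single ray. Integrate \eqref{EqAverage} against the invariant measure $\eta$ and sum over all $U$ with $g\in G_U$. This gives
$$\chi_{\omega_n}(g)=\int\one_{G_{U_n(C)}}(g)\varphi(g)\dd\eta(C,\varphi),$$
and \eqref{EqLimit} follows by dominated convergence.
\end{proof}
\begin{Lm}\label{LmFace}
If a character $\chi$ is given by \eqref{EqMain} for a probability measure on admissible pairs lying over $\omega$, then $\eta_\chi$ lies over $\omega$.
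\end{Lm}
\begin{proof}
Apply \eqref{EqRecover} to both measures. If $\{U_n(C)=U\}$ has positive measure, the $\eta_\chi$-average of $\varphi|_{G_U}$ over this set belongs to $F(\omega_n,U)$. A probability measure with barycenter in a closed face is concentrated on that face.
\end{proof}
\begin{Lm}\label{LmExists}
Over every $\omega\in\Omega$ lies an ergodic invariant probability measure on $\mathcal Z$.
\end{Lm}
\begin{proof}
The spaces $Y_n=\{(U,\varphi):U\in\mathcal U_n,\ \varphi\in F(\omega_n,U)\}$ are compact and nonempty. The equivariant maps $(U,\varphi)\mapsto(U^-,\varphi|_{G_{U^-}})$ make them an inverse system. By \eqref{EqInner}, the compact group $\varprojlim G/\rist_G(n)$ acts continuously on $Y=\varprojlim Y_n$. So $Y$ carries a $G$-invariant probability measure.

A point of $Y$ is a pair $(C,\varphi)$ lying over $\omega$, with $\varphi\in\ch(\sto(C))$. By part $2)$ of Lemma \ref{LmOrbits}, $\varphi$ is locally trivial off $C$, so the pair is admissible. The barycenter of our measure is thus a character $\chi$ to which Lemma \ref{LmFace} applies. Almost every ergodic component of $\eta_\chi$ lies over $\omega$.
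\end{proof}
Let $\omega\in\Omega$, and let $\eta$ be an ergodic measure lying over it. By \eqref{EqLimit} the limit $\chi_\omega$ exists and is the $\eta$-average of the functions $\one_{\sto(C)}\varphi$. The pairs $(C,\one_{\sto(C)}\varphi)$ are admissible and lie over $\omega$. By Lemma \ref{LmFace}, $\eta_{\chi_\omega}$ lies over $\omega$. In particular, $\chi_\omega$ determines $\omega$.

If $G$ has negligible germs, the right sides of \eqref{EqLimit} and \eqref{EqMain} coincide for every ergodic $\eta$. Then Lemmas \ref{LmErgodicRay} and \ref{LmExists} and Theorem \ref{ThMain} show that the $\chi_\omega$ are exactly the indecomposable characters.

Conversely, assume that every indecomposable character has this form, and let $C\in\mathcal C$. By Corollary \ref{CoMain}, $\psi_C^\p=\chi_\omega$ for some $\omega$. The measure corresponding to $\psi_C^\p$ then lies over $\omega$, and \eqref{EqLimit} gives $\psi^\p_C(g)=\lambda_{[C]}(\{B:g\in\sto(B)\})$ for all $g$. Hence $\st(B)=\sto(B)$ almost everywhere.\qed

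\subsection{The proof of Proposition \ref{PropGerms}.}
Let $K$ be as in the definition of a regular branch group. Its closure $\overline K$ has finite index in $\overline G$, so it has finitely many orbits on $\partial T_d$. They are closed, hence open, hence unions of cylinders of some level $k$. Let $L_n$ be the pointwise stabilizer of $V_n$ in $\overline G$. It contains a copy of $\overline K$ below each vertex of $V_n$. Thus the orbit $L_nx$ of a point $x$ contains the cylinder of level $n+k$ around $x$ and is contained in the one of level $n$. The Haar measure of $L_n$ projects to the normalized restriction of $\mu$ to this orbit.

Fix $g\in G$, and choose $l$ such that every nontrivial section of $g$ moves a vertex of level $l$. Let $x$ be a non-interior point of $\fix(g)$. All sections of $g$ along $x$ are nontrivial. So $L_nx$ contains a cylinder of level $n+k+l$ disjoint from $\fix(g)$, and
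\begin{equation}\label{EqPorous}
\lambda(\{u\in L_n:ux\in\fix(g)\})\leqslant(1-d^{-k-l})\lambda(L_n)\quad\text{for all }n.
\end{equation}
Now fix $C$ and put $A=\{h\in\overline G:hC\subset\fix(g)\}$. By martingale convergence, $\lambda(A\cap L_nh)/\lambda(L_n)\to1$ for almost all $h\in A$. For such $h$ no point $x\in hC$ satisfies \eqref{EqPorous}. Therefore $hC$ lies in the interior of $\fix(g)$, that is, $g\in\sto(hC)$.\qed

\subsection{The proof of Corollary \ref{CoStable}.}
The limits of normalized finite-dimensional traces form a closed convex set. By Theorem \ref{ThBranch} it suffices to show that it contains $\chi_q$ for each $q\in\Omega_n$. Take $(U,\rho)\in q$. For $k\geqslant n$ let $N_k$ be the pointwise stabilizer of $V_k$ in $G_{\partial T\setminus U}$. The subgroup $G_U\times N_k$ has finite index in $G$. Define $\rho_k$ on it by $\rho_k(ab)=\rho(a)$ for $a\in G_U$, $b\in N_k$.

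The function $\rho_k$ is invariant under conjugation by $\rist_G(n)$. The average of its conjugates over $G/\rist_G(n)$ is the normalized trace of a finite-dimensional induced representation of $G$. Since $\bigcap N_k=\{e\}$, we have $\rho_k\to\rho$ pointwise, and these averages converge to $\chi_q$. The statement on stability now follows from \cite{HS}.\qed

\section{Embeddings into the hyperfinite factor: the proof of Theorem \ref{ThEmbeddings}.}\label{SecEmbeddings}
Let $\mathcal R=\{(gx,x):g\in G,\ x\in\partial T\}$. Composing a generating embedding with the trace of $\mathfrak R$ gives a faithful indecomposable character $\chi$ with $\mathcal M_\chi\cong\mathfrak R$. All such characters arise in this way, and embeddings in the same $\aut(\mathfrak R)$-orbit give the same character. We use Connes' theorem \cite{Connes} that a separable II$_1$ factor is injective if and only if it is isomorphic to $\mathfrak R$. The implication $2)\Rightarrow1)$ is trivial.

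\subsection{$3)\Rightarrow2)$.}
The set $\mathfrak F$ of faithful indecomposable characters is a $G_\delta$ in $\ch(G)$. By Corollary \ref{CoMain} all of them are of type II$_1$. For a finite $S\subset G$ and $\varepsilon>0$ let $O(S,\varepsilon)$ consist of those $\chi\in\mathfrak F$ for which some finite-dimensional $*$-subalgebra of $\mathcal M_\chi$ is at $\|\cdot\|_2$-distance less than $\varepsilon$ from each element of $\pi_\chi(S)$.

This set is open in $\mathfrak F$. Indeed, if $\chi_n\to\chi$, then $\pi_\chi(g)\mapsto(\pi_{\chi_n}(g))_n$ extends to a trace-preserving embedding of $\mathcal M_\chi$ into any tracial ultraproduct of the $\mathcal M_{\chi_n}$, and finite systems of matrix units in the ultraproduct lift to the factors. By \cite{MvN}, the intersection of all $O(S,\varepsilon)$ is $\mathfrak H=\{\chi\in\mathfrak F:\mathcal M_\chi\cong\mathfrak R\}$. So $\mathfrak H$ is a Polish space. It suffices to find in it a nonempty subset without isolated points, since the closure of such a subset has cardinality $2^{\aleph_0}$.

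Let $C=\{x_1,\ldots,x_k\}$ be finite and nonempty. Equip $(\partial T)^k$ with the image of $\lambda$ under $h\mapsto(hx_1,\ldots,hx_k)$. Then $\psi_C^\p(g)$ is the measure of the fixed point set of $g$ in this space. All marginals equal $\mu$, and the orbit relation of $G$ is contained in $\mathcal R^k$, so it is hyperfinite. Its von Neumann algebra is finite and injective. Hence so is the subalgebra $\mathcal M_{\psi_C^\p}$ generated by $G$. By Corollary \ref{CoMain} we get $\psi_C^\p\in\mathfrak H$.

By Lemma \ref{LmOrbits} there are $u_n\in G$ fixing $V_n$ with $u_nx_1\notin C$. Put $C_n=C\cup\{u_nx_1\}$. Then $[C_n]\neq[C]$, so $\psi^\p_{C_n}\neq\psi^\p_C$. For $g\in G$ and $A=\{h\in\overline G:hx_1\in\fix(g)\}$ we have
$$0\leqslant\psi_C^\p(g)-\psi_{C_n}^\p(g)\leqslant\lambda(A\setminus Au_n^{-1})\to0,$$
because $u_n\to e$ in $\overline G$. Thus the characters $\psi_C^\p$ with $C$ finite and nonempty form the required subset.

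\subsection{$1)\Rightarrow3)$.}
Let $G$ act on $L^\infty(\mathcal R)$ by $(gF)(y,x)=F(g^{-1}y,x)$, and regard $L^\infty(\partial T,\mu)$ as the subalgebra of functions of $y$. It suffices to construct a $G$-invariant state $m$ on $L^\infty(\mathcal R)$ extending $\mu$. Indeed, the formula $\int fP(F)\dd\mu=m(fF)$ then defines a positive unital map $P:L^\infty(\mathcal R)\to L^\infty(\partial T)$ which is $G$-equivariant and $L^\infty(\partial T)$-linear. Every partial transformation of $\mathcal R$ is piecewise given by elements of $G$, so it commutes with $P$. Thus $P$ is a left invariant mean on $\mathcal R$, and a relation with such a mean is hyperfinite by the Connes--Feldman--Weiss theorem \cite{CFW}.

Let $\chi$ be a faithful indecomposable character with $\mathcal M_\chi\cong\mathfrak R$, and let $[C]$ be its singular class. By Corollary \ref{CoMain} there is a point $x_0\in C$. Let $\mu_C$ be the invariant probability measure on the orbit of $x_0$ under the compact group $\{h\in\overline G:hC=C\}$, and put $\mu_{hC}=h_*\mu_C$ for $h\in\overline G$. Then $\mu_B$ is supported on $B$, and $\int\mu_B\dd\lambda_{[C]}(B)=\mu$.

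Let $\varphi_B$, $B\in[C]$, be the functions constructed for $\chi$ in Subsection \ref{SubsecField}, with GNS triples $(\pi_B,\mathcal H_B,\xi_B)$. Since $\chi=\int\varphi_B\dd\lambda_{[C]}$, there is an isometric intertwiner
$$W:\mathcal H_\chi\to\int^\oplus\mathcal H_B\dd\lambda_{[C]}(B),\qquad W\xi_\chi=(\xi_B)_B .$$
As $\varphi_B$ vanishes outside $\st(B)$, the space $\mathcal H_B$ is the orthogonal sum, over $g\in G/\st(B)$, of the closed spans $\mathcal H_{B,g}$ of $\pi_B(g\,\st(B))\xi_B$. For $F\in L^\infty(\mathcal R)$ let $\widehat F$ be the decomposable operator acting on $\mathcal H_{B,g}$ as the scalar
$$\int F(gx,x)\dd\mu_B(x).$$
This scalar depends only on the coset $g\,\st(B)$. Changing $F$ on a null set changes it only for a null set of $B$. The map $F\mapsto\widehat F$ is positive and unital. It is $G$-equivariant, because $\pi_B(h)\mathcal H_{B,g}=\mathcal H_{B,hg}$.

For $f\in L^\infty(\partial T)$ the scalar equals $a(gB)$, where $a(B)=\int f\dd\mu_B$. By Lemma \ref{LmAdmissible}, the projection-valued measure $E$ of $\pi_B$ is concentrated at $gB$ on the subspace $\mathcal H_{B,g}$. So $\widehat f=\int a\dd E$. Since $W$ intertwines the projection-valued measures, $W^*\widehat fW$ belongs to $\mathcal M_\chi$, and its trace is $\int a\dd\lambda_{[C]}=\int f\dd\mu$.

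By injectivity there is a conditional expectation $\Phi:B(\mathcal H_\chi)\to\mathcal M_\chi$. The state $m(F)=\tau(\Phi(W^*\widehat FW))$ is $G$-invariant and extends $\mu$.\qed

\section{A branch group with property (T): the proof of Theorem \ref{ThKazhdan}.}\label{SecKazhdan}
As in \cite{CK,BK}, we take a group generated by transvections over an algebra with several operations. Subsection \ref{SubsecT} and Lemma \ref{LmRing} follow the arguments of \cite{BK}. The new point is a choice of operations which makes the group self-similar and branch.

Let $p=67$, and let $A$ be the ring of sequences $x=(x(0),x(1),\ldots)$ over $\mathbb F_p$, with pointwise operations and unit $\one$. Put
$$\delta=(1,0,0,\ldots),\qquad Sx=(0,x(0),x(1),\ldots),\qquad(\Sigma x)(m)=x(0)+\dots+x(m).$$
Identify $A^5$ with $\partial T_d$, $d=p^5$, the $m$th letter of $(x_1,\ldots,x_5)$ being $(x_1(m),\ldots,x_5(m))$. If $f:A^5\to A$ does not depend on $x_i$, let $e_i(f)$ be the bijection of $A^5$ which adds $f$ to $x_i$. Clearly $e_i(f)e_i(f')=e_i(f+f')$. Let $\Gamma$ be generated by the nine elements
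\begin{equation}\label{EqGenerators}
e_i(x_{i+1})\ \ (i\in\mathbb Z/5),\qquad e_1(x_2x_3),\quad e_1(Sx_2),\quad e_1(\Sigma x_2),\quad e_1(\delta).
\end{equation}
They have order $p$. They are automorphisms of $T_d$, since the $m$th letter of the image depends only on the letters numbered $0,\ldots,m$.

If $i\neq l$, $f$ depends on neither $x_i$ nor $x_l$, and $u$ does not depend on $x_i$, then
\begin{equation}\label{EqCommutator}
e_l(f)^{-1}e_i(u)e_l(f)e_i(u)^{-1}=e_i\big(u|_{x_l\mapsto x_l+f}-u\big).
\end{equation}

\subsection{Property (T).}\label{SubsecT}
We use the angle criterion of \cite{DJ,EJ} and include its short proof. Two generators with the same index commute. Two generators with different indices can be written as $e_l(f)$ and $e_i(u)$ as in \eqref{EqCommutator}, with $u$ additive in $x_l$ or independent of it. Their commutator is then $e_i(u')$ with $u'$ independent of $x_i$ and $x_l$, so it commutes with both. Hence any two generators generate a quotient of the Heisenberg group over $\mathbb F_p$.

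In a unitary representation of $\Gamma$ let $A_r$, $1\leqslant r\leqslant9$, be the projection onto the orthogonal complement of the vectors fixed by the $r$th generator. Put $c=p^{-1/2}$. An irreducible representation of the Heisenberg group has dimension $1$ or $p$. In the second case one generator acts as a cyclic shift and the other as a diagonal matrix with distinct eigenvalues. Their fixed spaces are then lines meeting at an angle with cosine $c$. So for $r\neq s$ the spectrum of $A_r+A_s$ lies in $\{0,1,2,1\pm c\}$. Therefore $(A_r+A_s)^2\geqslant(1-c)(A_r+A_s)$, that is, $A_rA_s+A_sA_r\geqslant-c(A_r+A_s)$. For $\Delta=\sum A_r$ we obtain
$$\Delta^2\geqslant(1-8c)\Delta,\qquad\text{where }1-8c>0 .$$
If the representation has almost invariant vectors, then $0$ lies in the spectrum of $\Delta$. It is isolated there, so $\ker\Delta\neq0$. This kernel consists of $\Gamma$-invariant vectors. Thus $\Gamma$ has property (T).

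\subsection{The branch structure.}
Let $\mathcal F$ be the set of maps $f:A^2\to A$ such that $e_i(f(x_j,x_k))\in\Gamma$ for all distinct $i,j,k$.
\begin{Lm}\label{LmRing}
The set $\mathcal F$ is a ring containing $x$, $y$, $\delta$ and $\one$, and it is closed under $f\mapsto Sf$ and $f\mapsto\Sigma f$. The group $\Gamma$ is perfect.
\end{Lm}
\begin{proof}
The elements $e_i(x_{i+1})$ generate $SL_5(\mathbb F_p)$. This group contains the even permutations of the coordinates, which are transitive on ordered triples of distinct indices. So membership in $\mathcal F$ can be checked on a single triple. In particular $x,y,xy,Sx,\Sigma x,\delta\in\mathcal F$. Clearly $\mathcal F$ is an additive group.

Let $f,g\in\mathcal F$, both evaluated at $(x_2,x_3)$. Apply \eqref{EqCommutator} to $e_4(f)$ and each of $e_1(Sx_4)$, $e_1(\Sigma x_4)$, $e_1(x_4x_5)$. We find that $\Gamma$ contains $e_1(Sf)$, $e_1(\Sigma f)$ and $e_1(fx_5)$. Applying it to $e_5(g)$ and $e_1(fx_5)$ gives $e_1(fg)\in\Gamma$. Also $\one=\Sigma\delta$.

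Finally, $e_i(f(x_j,x_k))$ is a commutator of $e_l(f(x_j,x_k))$ and $e_i(x_l)$ for $l\notin\{i,j,k\}$. So every generator is a commutator in $\Gamma$.
\end{proof}
For $x\in A$ let $x'$ be $x$ with its first entry deleted. We have
$$(xy)'=x'y',\qquad(Sx)'=Sx'+x(0)\delta,\qquad(\Sigma x)'=\Sigma x'+x(0)\one,\qquad\delta'=0 .$$
Hence the generators \eqref{EqGenerators}, the identity, and the elements $e_1(Sx_2+b\delta)$ and $e_1(\Sigma x_2+b\one)$ with $b\in\mathbb F_p$ form a finite subset of $\Gamma$ closed under taking sections. So $\Gamma$ is closed under taking sections and consists of finite-state automorphisms.

The elements $e_i(\delta)$ and $e_i(\delta x_j)$ of $\Gamma$ generate the affine group $\mathbb F_p^5\rtimes SL_5(\mathbb F_p)$ acting on the first letter only. This group is transitive on $V_1=\mathbb F_p^5$ and on the affine hyperplanes in $V_1$.

For $L\subset V_1$ and $s\in\aut(T_d)$ let $s^L$ be the automorphism which fixes $V_1$, acts as $s$ below each vertex of $L$, and is trivial elsewhere. Each generator has the form $s=e_i(f(x_j,x_k))$, where $f$ is one of $x$, $xy$, $Sx$, $\Sigma x$, $\delta$. Put $\bar x=x-\delta x=Sx'$. The map $\tilde f(x,y)=Sf(x',y')$ equals, respectively,
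$$\bar x,\qquad\bar x\bar y,\qquad S\bar x,\qquad\Sigma\bar x,\qquad S\delta,$$
so $\tilde f\in\mathcal F$. The map $\kappa(x)=\one-(\Sigma(\delta x))^{p-1}$ also lies in $\mathcal F$. It equals $\one$ if $x(0)=0$ and vanishes otherwise. Therefore
$$s^L=e_i\big(\kappa(x_j)\tilde f(x_j,x_k)\big)\in\Gamma\qquad\text{for }L=\{a\in\mathbb F_p^5:a_j=0\}.$$
Conjugating by the affine group, we get $s^L\in\Gamma$ for every affine hyperplane $L$ and every generator $s$. Thus $\Gamma^L=\{s^L:s\in\Gamma\}$ is contained in $\Gamma$ for all such $L$.

Now $[s^L,t^{L'}]=[s,t]^{L\cap L'}$ and $\Gamma$ is perfect. So the sets $L$ with $\Gamma^L<\Gamma$ are closed under intersection. A point is an intersection of five hyperplanes, whence $\Gamma^d<\Gamma$. Together with transitivity on $V_1$ this implies transitivity on all levels. Hence $\Gamma$ is regular branch, with $K=\Gamma$.

It remains to exclude generating embeddings. If the orbit relation of $\Gamma$ on the non-atomic space $(\partial T_d,\mu)$ were an increasing union of finite relations, we could choose for each of them an invariant set of measure $1/2$. These sets would give almost invariant vectors in $L^2(\mu)\ominus\mathbb C$. This is impossible, since the action is ergodic and $\Gamma$ has property (T). Theorem \ref{ThEmbeddings} completes the proof.\qed

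\end{document}
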